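\documentclass{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\kb}{\overline{k}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
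\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Lifts of the field of norms via the Sen operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the totally ramified $p$-adic Lie extensions of a $p$-adic field
whose field of norms lifts to characteristic zero, together with its Galois
action and a Frobenius. This answers a question of Berger. The criterion is
that a vector bundle on the Fargues--Fontaine curve, built from the Sen
operator, has complex multiplication. It excludes the false Tate curve
extension and all $\mathrm{GL}_2$-extensions, and it produces lifts for some
extensions with simple Lie algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ with residue field $k=\F_q$. Let
$K_\infty|K$ be a totally ramified Galois extension whose group $\Gamma$ is a
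$p$-adic Lie group of dimension $h\geq1$. Its field of norms is a local field
$X=k((t))$ with a faithful action of $\Gamma$.

Let $E|\Q_p$ be a finite extension with residue field $k$ and uniformizer
$\pi$. A \emph{lift of $X$ with coefficients in $E$} is an $\O_E$-algebra $A$
which is a complete discrete valuation ring with uniformizer $\pi$ and residue
field $X$, together with an $\O_E$-linear lift $\varphi$ of $x\mapsto x^q$ and
an $\O_E$-linear action of $\Gamma$ that lifts the given one and commutes with
$\varphi$. We say that \emph{$X$ lifts} if there is a lift for some $E$. This
article is about the following problem, posed by Berger \cite{Be14}.

\begin{question}\label{q}
For which extensions $K_\infty|K$ does the field of norms lift?
\end{question}

Our answer is in terms of a $G_K$-equivariant vector bundle $\cE$ of rank $h$
on the Fargues--Fontaine curve. It depends only on the Galois representation
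$\g=\mathrm{Lie}\,\Gamma$ and on the Sen operator, and is defined in
\S\ref{ss:sen}.

\begin{theorem}\label{t:main}
The field of norms of $K_\infty|K$ lifts if and only if $\cE$ has complex
multiplication, that is, $\End_{G_K}(\cE)$ contains a field of degree $h$ over
$\Q_p$.
\end{theorem}

\subsection{The perspective of $(\varphi,\Gamma)$-modules}
If $A$ is a lift, then $\O_E$-representations of $G_K$ are classified by
\'etale $(\varphi,\Gamma)$-modules over $A$, which is a ring of Laurent series
in one variable \cite{Fo90}, \cite[\S2]{Be14}. Question~\ref{q} thus asks for
which towers Fontaine's theory exists in its original form. The standard
examples are the cyclotomic tower \cite{Fo90} and the Lubin--Tate towers
\cite{KR09}, along with variants of these. All of them have abelian Lie
algebra.

The known obstructions concern lifts of a special shape. Berger \cite{Be14}
proves that $\Gamma$ is abelian if there is a lift \emph{of finite height},
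meaning that $\varphi(T)\in\O_E[[T]]$ for a lift $T$ of $t$. Such lifts were
studied further by Cais--Davis \cite{CD15}, and related to relative
Lubin--Tate groups by Berger \cite{Be16} and Poyeton \cite{Po22}. These
arguments evaluate power series at points of the open unit disc. An element of
$A$ need not converge at any point, so they do not apply to a general lift. We
do not know an earlier example of an extension for which $X$ does not lift,
nor one with non-abelian $\g$ for which it does.

\subsection{The perspective of Sen theory}\label{ss:sen}
Let $C$ be the completion of $\overline K$. Sen \cite{Se80} attaches to
$K_\infty|K$ a $G_K$-invariant element $\Theta\in\g\otimes C$, which acts as
the Sen operator on every representation of $\Gamma$. It lies in
$\g'\otimes C$ for no proper subspace $\g'\subset\g$
\cite[Theorem~11]{Se80}. We normalize it so that $\Q_p(1)$ has weight $1$.

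We define $\cE$ by allowing the sections of $\g\otimes\O$ a simple pole at the
point $\infty$ of the curve, in the direction of $\Theta$. In other words,
$\cE$ is glued from
\[
 \g\otimes B_e\qquad\text{and}\qquad
 \g\otimes B_\dR^++B_\dR^+\cdot t_\dR^{-1}\widetilde\Theta ,
\]
where $B_e=B_{\mathrm{cris}}^{\varphi=1}$, the element $t_\dR$ is Fontaine's
period, and $\widetilde\Theta\in\g\otimes B_\dR^+$ is any lift of $\Theta$. In
practice the endomorphisms of $\cE$ are easy to compute, which leads to our
second result.

\begin{theorem}\label{t:examples}\leavevmode
\begin{enumerate}
\item Suppose that $\Gamma$ is abelian. Let $\Omega\subseteq K$ be the
$\Q_p$-span of the coordinates of $\Theta$ in a basis of $\g$. Then $X$ lifts
if and only if $\Omega$ is one-dimensional over a subfield of $K$ containing
$\Q_p$.
\item Suppose that $\g$ is not abelian and that $X$ lifts. Then $-1$ is an
eigenvalue of $\ad\Theta$ on $\mathfrak a\otimes C$ for every non-zero ideal
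$\mathfrak a\subseteq\g$. In particular, $\g$ has trivial centre.
\item For every $p$, there is an extension $K_\infty|K$ for which $X$ lifts
and $\g$ is a form of $\mathfrak{sl}_2$.
\end{enumerate}
\end{theorem}

By (1), if $[K:\Q_p]=3$, there is no lift for any totally ramified
$\Z_p^2$-extension of $K$. By (2), there is none if $\Gamma$ is open in
$\mathrm{GL}_n(\Z_p)$ with $n\geq2$. There is also none for the false Tate
curve extension $\Q_p(\mu_{p^\infty},p^{1/p^\infty})$, $p$ odd, where
$\ad\Theta$ has eigenvalues $0$ and $1$. Part (3) shows that Berger's theorem
becomes false without the assumption of finite height.

\subsection{A formal group acting on the field of norms}
Let $\cG$ be the Honda formal group of height $h$ over $\F_p$, and let $\m$ be
the maximal ideal of $\O_{C^\flat}$. The main step is to show that for
\emph{every} $K_\infty|K$, elements of $\Gamma$ close to $1$ act on
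$X^{\mathrm{sep}}$ like translations in $\cG$, up to errors of infinite order.
We construct a linear map $\iota\colon\g\to\cG(\m)$ and an action
$\delta\colon X^{\mathrm{sep}}\to X^{\mathrm{sep}}[[s]]$ of $\cG$ such that
\[
 \gamma(f)\sim(\delta f)\big(\iota(\log\gamma)\big)\qquad(\gamma\to1)
\]
as an asymptotic expansion. The series need not converge. This is what allows
a commutative formal group to describe a non-commutative $\Gamma$: commutators
are too small to appear in the expansion.

The Galois group acts on the pair $(\cG,\delta)$. We prove that lifts of $X$
correspond to deformations of $\cG$ which respect this action and the
Frobenius. Since a one-dimensional formal group in characteristic zero has a
commutative ring of endomorphisms, this is a strong condition. Finally,
$\iota$ identifies the vector bundle of $\cG$ with $\cE$.

\begin{remark}
Berger--Rozensztajn \cite{BR25} characterize the field of norms inside its
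completed perfection by the regularity of the maps $\gamma\mapsto\gamma(f)$.
They use the ramification estimate which is also our starting point. Our
interpolation nodes are well distributed in the sense of Amice \cite{Am64}.
Lemma~\ref{l:sen} is an approximate form of the theorem of Berger--Colmez
\cite{BC16} that $\Theta$ kills locally analytic vectors. The passage from a
line in $\g\otimes C$ to a bundle is as in Scholze--Weinstein \cite{SW13}, and
the embedding in Lemma~\ref{l:hopf} is familiar for Lubin--Tate groups from
\cite{Co02}, \cite{KR09}.
\end{remark}

\subsection{Plan of the paper}
Section~\ref{s:taylor} constructs $\iota$ and $\delta$, working in
characteristic $p$. Section~\ref{s:sen} relates them to $\Theta$. We prove
Theorem~\ref{t:main} in Section~\ref{s:lifts} and Theorem~\ref{t:examples} in
Section~\ref{s:examples}.

\subsection*{Notations}\leavevmode
\begin{enumerate}
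\item $F=X^{\mathrm{sep}}$. By \cite{Wi83}, it is a $G_K$-stable subfield of
$C^\flat$, and $\Gal(F|X)=\Gal(\overline K|K_\infty)$. The valuation $v$ of
$C^\flat$ is normalized by $v(t)=1$.
\item $Q=p^h$, and $\cG$ is the reduction of the formal group law with
logarithm $\sum_{i\geq0}p^{-i}s^{Q^i}$. Thus $[p](s)=s^Q$, and $\cG(\m)$ is a
$\Q_p$-vector space. Over any field containing $\F_Q$, the endomorphism ring
of $\cG$ is the maximal order $\O_D\subseteq\F_Q[[s]]$ of a central division
algebra $D$ of dimension $h^2$ over $\Q_p$. We let $\Pi_q\in\O_D$ be
$s\mapsto s^q$.
\item $\chi$ is the cyclotomic character, and $R^\pf$ is the perfection of a
reduced $\F_p$-algebra $R$.
\item For a power series $\Phi$, we write $\Phi_{<j}$ for its part of total
degree $<j$.
\end{enumerate}

\section{Taylor expansions of the Galois action}\label{s:taylor}

\subsection{Recollections on ramification}
Fix an open normal uniform subgroup $\Gamma_0=\exp(\Lambda)$ of $\Gamma$, and
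set $\Gamma_n=\exp(p^n\Lambda)$. Then $\Gamma_{n+1}$ has index $Q$ in
$\Gamma_n$, and $[\Gamma_n,\Gamma_m]\subseteq\Gamma_{n+m}$. For
$\xi,\xi'\in p^n\Lambda$ we have $\exp(\xi)\exp(\xi')\equiv\exp(\xi+\xi')$
modulo $\Gamma_{2n}$. Put
\[
 d_\gamma=\gamma t-t,\qquad\text{so that}\qquad
 v(d_\gamma-d_{\gamma'})=v(d_{\gamma^{-1}\gamma'}).
\]

\begin{lemma}[Sen, Wintenberger]\label{l:ram}
There are $c_1,c_2>0$ such that $c_1Q^n\leq v(d_\gamma)\leq c_2Q^n$ for all
$n\geq0$ and all $\gamma\in\Gamma_n\setminus\Gamma_{n+1}$.
\end{lemma}

\begin{proof}
Let $\Gamma^x$ be the upper ramification filtration, and let
$\psi(x)=\int_0^x[\Gamma:\Gamma^y]\,dy$. By \cite[\S3.3]{Wi83}, we have
$v(d_\gamma)\geq\psi(x)+1$ if and only if $\gamma\in\Gamma^x$. By \cite{Se72},
there is a constant $c$ such that
$\Gamma^{ne+c}\subseteq\Gamma_n\subseteq\Gamma^{ne-c}$ for large $n$, where
$e$ is the absolute ramification index of $K$. So $\psi(x)/Q^{x/e}$ lies
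between two positive constants for $x\geq1$, and the lemma follows.
\end{proof}

\begin{definition}
Let $f$ be a $C^\flat$-valued function defined near the identity of
$\Gamma^r$. Its \emph{order} is
\[
 \ord(f)=\liminf_{n\to\infty}\ Q^{-n}\inf_{\Gamma_n^r}v(f).
\]
We say that $\Phi\in C^\flat[[u_1,\dots,u_r]]$ is an \emph{expansion} of $f$,
and write $f\sim\Phi$, if the order of
$f-\Phi_{<j}(d_{\gamma_1},\dots,d_{\gamma_r})$ tends to infinity with $j$.
\end{definition}

Non-zero constants have order $0$, and $\ord(d_\gamma)\geq c_1$. Hence
expansions are compatible with sums and products.

Since $F=F^{p^n}[t]$ for all $n$, a homomorphism from $F$ to a power series
ring over $F$ is determined by its constant term and its value on $t$. Let
$\tau\colon F\to F[[u]]$ be the Taylor homomorphism, for which
$\tau f\equiv f\bmod u$ and $\tau t=t+u$. For $f\in\O_X$ we have
$\tau f\in\O_X[[u]]$ and $\gamma f=(\tau f)(d_\gamma)$.

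Any $f\in F$ is fixed by $\Gal(\overline K|K'K_\infty)$ for some finite Galois
extension $K'|K$, and $\Gal(K'K_\infty|K')$ is an open subgroup of $\Gamma$.
So $\gamma f$ is defined for $\gamma$ close to $1$.

\begin{lemma}\label{l:exp}
A function has at most one expansion. For every $f\in F$ we have
$\gamma f\sim\tau f$.
\end{lemma}

\begin{proof}
Suppose that $0\sim\Phi\neq0$. Among the monomials of $\Phi$, choose $u^a$
with $a_r$ minimal, then $a_{r-1}$ minimal, and so on. Choose $l_i\geq0$ with
$c_1Q^{l_i}>\sum_{i'<i}a_{i'}c_2Q^{l_{i'}}$, and take
$\gamma_i\in\Gamma_{n+l_i}\setminus\Gamma_{n+l_i+1}$. For fixed $j>\sum a_i$
and large $n$, the term $u^a$ strictly dominates in
$\Phi_{<j}(d_{\gamma_1},\dots,d_{\gamma_r})$. This bounds the order of that
function independently of $j$, a contradiction.

Let $f$ be a simple root of $Z\in\O_X[Y]$. Both $\gamma f$ and
$(\tau f)_{<j}(d_\gamma)$ tend to $f$ as $\gamma\to1$. The polynomial
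$\gamma Z$ vanishes at the former, and its value at the latter has order
$\geq jc_1$. As $Z'(f)\neq0$, their difference has order $\geq jc_1$.
\end{proof}

\subsection{The formal group of a Lie extension}
The function $d_{\gamma'\gamma}$ is a power series in $d_{\gamma'}$. Up to a
commutator, it is also a power series in $d_\gamma$. We now turn this into a
statement about both variables at once.

\begin{proposition}\label{p:joint}
The function $(\gamma,\gamma')\mapsto d_{\gamma'\gamma}$ has an expansion
$\cF\in X[[u,u']]$.
\end{proposition}

\begin{proof}
Write $\tau_\gamma=\tau(\gamma t)=\sum_jf_j(\gamma)u^j\in\O_X[[u]]$, so that
$\gamma'\gamma t=\tau_\gamma(d_{\gamma'})$. As the $f_j$ are bounded, it
suffices to show that each $f_j$ has an expansion in $X[[u]]$. Fix $j$.

\subsubsection*{Step 1: Approximation on $\Gamma_n$}
We claim that for large $n$ there are series $\Phi_n\in X[[u]]$, with all
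coefficients of valuation $\geq-jc_1Q^n$, such that
\begin{equation}\label{e:approx}
 v\big(f_j(\gamma)-\Phi_n(d_\gamma)\big)\geq e_n\quad\text{for all }
 \gamma\in\Gamma_n,\qquad\text{where }e_n/Q^n\to\infty.
\end{equation}

Let $R=c_1Q^n$ and $m=\lfloor n/2\rfloor$. The subgroup
$\Gamma[R]=\{\gamma:v(d_\gamma)\geq R\}$ satisfies
$\Gamma_n\subseteq\Gamma[R]\subseteq\Gamma_{n-c}$ for an integer $c$
independent of $n$. Choose representatives $\gamma_0=1,\gamma_1,\dots$ of
$\Gamma_m/\Gamma[R]$ and put
\[
 d_i=d_{\gamma_i},\qquad L_i(u)=\prod_{l\neq i}\frac{u-d_l}{d_i-d_l},\qquad
 w=\sum_{l\neq0}v(d_l).
\]
The function $v(d_\gamma)$ is constant and $<R$ on each non-trivial coset of
$\Gamma[R]$. So the denominator of $L_i$ has valuation $w$ for every $i$. On
the disc $v(u)\geq R$ we have $v(u-d_l)=v(d_l)$ for $l\neq0$. Hence on this
disc
\[
 v(L_i(u))\geq0\qquad\text{and}\qquad v\Big(\prod_l(u-d_l)\Big)\geq w.
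\]
For $m\leq l<n-c$, at least $Q^{n-c-l-1}$ of the $\gamma_i$ lie in
$\Gamma_l\setminus\Gamma_{l+1}$. Therefore $w\geq(n-c-m)c_1Q^{n-c-1}$, and
$w/Q^n\to\infty$.

Let $\gamma\in\Gamma_n$. Weierstrass division gives
\[
 \tau_\gamma(u)\equiv\sum_i\tau_\gamma(d_i)L_i(u)
 \mod\ \prod_l(u-d_l)\cdot\O_X[[u]].
\]
The value $\tau_\gamma(d_i)=\gamma_i\gamma t$ differs from
$\gamma\gamma_it=\tau_{\gamma_i}(d_\gamma)$ by an element of valuation
$\geq c_1Q^{n+m}$. Let $L_{ij}$ be the coefficient of $u^j$ in $L_i$; it has
valuation $\geq-jR$. Comparing coefficients of $u^j$ proves the claim, with
\[
 \Phi_n=\sum_iL_{ij}\tau_{\gamma_i}\qquad\text{and}\qquad
 e_n=\min(w,c_1Q^{n+m})-jR.
\]

\subsubsection*{Step 2: Passage to the limit}
The coefficients of $\Psi_n=\Phi_{n+1}-\Phi_n$ have valuation
$\geq-jc_1Q^{n+1}$. Moreover $v(\Psi_n(d_\gamma))\geq e_n':=\min(e_n,e_{n+1})$
for $\gamma\in\Gamma_{n+1}$.

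Fix $J\geq1$, and choose $J$ elements of $\Gamma_{n+1}$ that are distinct
modulo $\Gamma_{n+J+1}$. The corresponding points $d_\gamma$ have valuation
$\geq c_1Q^n$, and their differences have valuation $\leq c_2Q^{n+J}$. Divide
$\Psi_n$ by the monic polynomial with these roots. By Lagrange's formula, the
coefficients of the remainder have valuation $\geq e_n'-Jc_2Q^{n+J}$. In the
other summand, the coefficient of $u^a$ has valuation $\geq(J-a-jQ)c_1Q^n$.
Since $J$ is arbitrary, the coefficient $\Psi_{n,a}$ of $u^a$ satisfies
$v(\Psi_{n,a})/Q^n\to\infty$ for each $a$.

Thus the $\Phi_n$ converge coefficientwise to some $\Phi\in X[[u]]$, and for
each $a$ the coefficients of $(\Phi_n-\Phi)_{<a}$ have valuation growing
faster than $Q^n$. For $\gamma\in\Gamma_n$, the terms of degree $\geq a$ in
$\Phi_n(d_\gamma)$ have valuation $\geq(a-j)c_1Q^n$. With \eqref{e:approx},
this gives $\ord(f_j-\Phi_{<a}(d_\gamma))\geq(a-j)c_1$. So $f_j\sim\Phi$.
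\end{proof}

\begin{corollary}
The series $\cF$ is a commutative formal group law of height $h$ over $X$.
\end{corollary}

\begin{proof}
The unit and associativity axioms follow from those of $\Gamma$ by uniqueness
of expansions. So does commutativity, since
$v(d_{\gamma\gamma'}-d_{\gamma'\gamma})\geq c_1Q^{2n}$ on $\Gamma_n^2$. We
have $d_{\gamma^p}\sim[p]_\cF$, so $[p]_\cF\neq0$ by Lemma~\ref{l:ram}. Let
$bu^{Q'}$ be its leading term. For $\gamma\in\Gamma_0\setminus\Gamma_1$ and
large $n$ we get
$v(d_{\gamma^{p^{n+1}}})=Q'v(d_{\gamma^{p^n}})+v(b)$. By Lemma~\ref{l:ram},
this forces $Q'=Q$.
\end{proof}

\subsection{The action on the field of norms}
Over a separably closed field, two formal group laws of the same finite height
are isomorphic (Lazard, see \cite[\S19.4]{Ha78}). We fix an isomorphism
$\theta=\sum_{i\geq1}\theta_is^i\colon\cG\to\cF$ over $F$, and define
\[
 \delta\colon F\to F[[s]],\qquad\delta f=(\tau f)(\theta(s)).
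\]
Let $\Delta,\delta'\colon F[[s]]\to F[[s,s']]$ be the homomorphisms
\[
 \Delta\Big(\sum b_is^i\Big)=\sum b_i\,(s+_\cG s')^i,\qquad
 \delta'\Big(\sum b_is^i\Big)=\sum(\delta b_i)(s')\,s^i.
\]

\begin{theorem}\label{t:taylor}\leavevmode
\begin{enumerate}
\item There is an injective $\Q_p$-linear map $\iota\colon\g\to\cG(\m)$ such
that $s_\gamma:=\iota(\log\gamma)$ has the expansion $\theta^{-1}$.
\item We have $\Delta\circ\delta=\delta'\circ\delta$. That is, $\delta$ is an
action of $\cG$ on $F$.
\item There is a continuous map $G_K\to\O_D^\times$, $g\mapsto a_g$, with
$g(\iota(\xi))=a_g(\iota(\Ad_g\xi))$. The formula
$g(\sum b_is^i)=\sum g(b_i)a_g(s)^i$ defines an action of $G_K$ on $F[[s]]$
for which $\delta$ is equivariant.
\end{enumerate}
\end{theorem}

By (1), we may use $s_\gamma$ in place of $d_\gamma$ in expansions. In this
variable $\gamma f$ has the expansion $\delta f$.

\begin{proof}
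(1) Put $\sigma_j(\gamma)=(\theta^{-1})_{<j}(d_\gamma)$. For $j'\geq j$, the
orders of
\[
 \sigma_j(\gamma^p)-\sigma_j(\gamma)^Q,\qquad
 \sigma_{j'}(\gamma)-\sigma_j(\gamma),\qquad
 \sigma_j(\gamma\gamma')-\big(\sigma_j(\gamma)+_\cG\sigma_j(\gamma')\big)
\]
tend to infinity with $j$. Let $b>0$. By the first two estimates, if $j$ is
large and $n$ is large in terms of $j$, then the function
$\xi\mapsto\sigma_j(\exp(p^n\xi))^{1/Q^n}\bmod t^b$ on $\Lambda$ does not
depend on $j$ and $n$. Letting $b\to\infty$ defines
$\iota\colon\Lambda\to\O_{C^\flat}$. Lemma~\ref{l:ram} gives
$c_1\leq v(\iota(\xi))\leq c_2$ for $\xi\notin p\Lambda$, and the third
estimate shows that $\iota$ is additive. So $\iota$ is continuous and
injective, and it extends linearly to $\g$. As
$\iota(p^n\xi)=\iota(\xi)^{Q^n}$, the construction gives
$s_\gamma\sim\theta^{-1}$.

(2) It suffices to compare the values on $t$, that is, to prove
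\begin{equation}\label{e:iter}
 \theta(s+_\cG s')=\theta(s')+\sum_i(\delta\theta_i)(s')\,s^i.
\end{equation}
Given $b$, choose $j$ with $\ord(d_\gamma-\theta_{<j}(s_\gamma))\geq b$.
Choose a finite Galois extension $K'|K$ such that $\theta_{<j}$ is fixed by
$\Gal(\overline K|K'K_\infty)$, and such that $G_{K'}$ acts trivially on the
compact set $\iota(\Lambda)$ modulo $t^b$. Then
$v(gs_\gamma-s_\gamma)\geq bQ^n$ for $g\in G_{K'}$ and $\gamma\in\Gamma_n$.
Applying a lift $g\in G_{K'}$ of $\gamma'$, we find that
$\gamma'(d_\gamma)-\sum_{i<j}\gamma'(\theta_i)s_\gamma^i$ has order $\geq b$.
Hence the two sides of \eqref{e:iter} are the expansions of the two sides of
$d_{\gamma'\gamma}=d_{\gamma'}+\gamma'(d_\gamma)$.

(3) Let $\tau_g^0=\tau(gt)-gt$. We have
$g(d_{g^{-1}\gamma g})=\gamma gt-gt\sim\tau_g^0$. So the function
$\gamma\mapsto g(\iota(\Ad_g^{-1}\log\gamma))$ has the expansion
\[
 a_g:=g(\theta)^{-1}\circ\tau_g^0\circ\theta
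\]
in the variable $s_\gamma$. This function is additive in $\log\gamma$. By
uniqueness of expansions, the invertible series $a_g$ is an endomorphism of
$\cG$, so $a_g\in\O_D^\times$. The difference in $\cG(\m)$ of
$g\circ\iota\circ\Ad_g^{-1}$ and $a_g\circ\iota$ is linear and of infinite
order, hence zero. This identity implies $a_{gg'}=g(a_{g'})a_g$, which says
that we get an action on $F[[s]]$. Each coefficient of $a_g$ is a continuous
function of $g$ with values in $\F_Q$, hence locally constant. Finally,
$g(\delta t)=gt+\tau_g^0(\theta(s))=\delta(gt)$, so $g\circ\delta=\delta\circ g$.
\end{proof}

Let $W_K$ be the Weil group of $K$. If $w\in W_K$ acts on $\kb$ by
$x\mapsto x^{q^m}$, we write $\deg w=m$. It acts on the coefficients of
$x\in\O_D$ by $w(x)=\Pi_q^mx\Pi_q^{-m}$. We therefore obtain a homomorphism
\[
 \rho\colon W_K\to D^\times,\qquad\rho(w)=a_w^{-1}\Pi_q^{\deg w}.
\]

\section{Comparison to Sen theory}\label{s:sen}

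Our aim in this section is to recover $\rho$ from $\Theta$. We use the
following facts on the Fargues--Fontaine curve \cite[\S4.4, \S8.2]{FF18}.
Semistable bundles of slope $0$ are trivial, and $H^0(\O)=\Q_p$. The stable
bundle $\O(1/h)$ of rank $h$ and degree $1$ has endomorphism algebra $D$. Its
space of sections is $\cG(\m)$, compatibly with $D$ and with the natural
action of $G_K$. The map to the fibre at $\infty$ has the coordinates
\[
 \ell_j\colon\cG(\m)\to C,\qquad
 \ell_j(x)=\sum_{i\in\Z}p^{-i}\big(x^{p^jQ^i}\big)^\sharp\qquad(0\leq j<h).
\]
These are continuous, $\Q_p$-linear and $G_K$-equivariant.

\subsection{Approximate coordinates}
\begin{lemma}\label{l:lambda}
For every $m\geq1$ there is $\lambda\in\m\cap F$ with
$\delta\lambda\equiv\lambda+_\cG s\bmod s^{p^m}$.
\end{lemma}

\begin{proof}
Let $N_i\subseteq\cG$ be the kernel of $s\mapsto s^{p^i}$, and let
$F'=F^{p^m}$. By Theorem~\ref{t:taylor}(2), $\delta$ defines an $F'$-linear
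action of $N_m$ on $F$. As $\theta_1\neq0$, it makes $\Spec F$ an $N_m$-torsor
over $F'$.

An element $\mu\in\m\cap F'$ lies in a complete subfield of $F'$. The fibre of
$s\mapsto s^{p^i}$ over $\mu$ therefore gives an $N_i$-torsor
$\Spec F'[x]/(x^{p^i}-\mu)$, with action $x\mapsto x+_\cG s$. This defines
homomorphisms
\[
 \kappa_i\colon\cG(\m\cap F')\to H^1_{\mathrm{fppf}}(F',N_i).
\]
It suffices to show that $\kappa_m$ is surjective, for then we can take
$\lambda=x$.

In the cohomology sequence of $0\to N_1\to N_i\to N_{i-1}\to0$, the class
$\kappa_i(\mu)$ maps to $\kappa_{i-1}(\mu)$, and $\kappa_1(\mu)$ maps to
$\kappa_i(\mu^{p^{i-1}})$. This reduces us to $\kappa_1$. If $h=1$, then $\cG$
is isomorphic to $\widehat{\mathbb G}_m$, and $\kappa_1$ becomes the
projection $1+(\m\cap F')\to F'^\times/F'^{\times p}$. If $h\geq2$, the
invariant differential of $\cG$ is $dx$, so $x+_\cG s\equiv x+s\bmod s^p$.
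Then $N_1=\alpha_p$, and $\kappa_1$ is the projection $\m\cap F'\to F'/F'^p$.
Both maps are surjective, because $F'^p$ is dense in the separably closed
field $F'$.
\end{proof}

We write $\bar g$ for the image of $g\in G_K$ in $\Gamma$.

\begin{lemma}\label{l:sen}
Let $\phi\colon\g\otimes C\to C$ be $C$-linear. Suppose that for every
$\varepsilon>0$ there are $z\in C$ and a finite extension $K'|K$ such that,
for all large $n$,
\[
 |gz-z-\phi(\log\bar g)|\leq\varepsilon|p|^n\qquad\text{for all }
 g\in G_{K'}\text{ with }\bar g\in\Gamma_n.
\]
Then $\phi(\Theta)=0$.
\end{lemma}

\begin{proof}
Embed $\Gamma$ into some $\mathrm{GL}_N(\Z_p)$, and extend $\phi$ to $M_N(C)$.
By the construction of the Sen operator \cite{Se80}, there is
$U\in\mathrm{GL}_N(C)$ such that
\[
 g(U)=\bar g^{-1}\exp(\log\chi(g)\,\Theta)\,U
\]
for all $g$ in an open subgroup of $G_K$.

Choose a small open normal uniform subgroup $\Gamma^+_0$ of
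$\Gal(K_\infty(\mu_{p^\infty})|K)$ which maps into $\Gamma_0$. Let $K_n$ be
the fixed field of $\Gamma_n^+=(\Gamma_0^+)^{p^n}$. Then
$\chi(\Gamma_n^+)=1+p^{n+n_0}\Z_p$ for a fixed $n_0$. For $g\in G_{K_n}$ in the
open subgroup above,
\[
 g(U)U^{-1}-1=\log\chi(g)\,\Theta-\log\bar g+O(p^{2n}).
\]

Fix $\varepsilon$. Approximate $U$, $\phi$ and $\phi(\Theta)$ by $U_0$,
$\phi_0$ and $\beta$ defined over $\overline K$. Enlarge $K'$ so that it is
Galois over $K$, these approximations are defined over it, and the formula for
$g(U)$ holds on $G_{K'}$. Put $y=z+\phi_0(UU_0^{-1})$ and $M=K'K_n$. If the
approximations are good enough and $n$ is large, then
\[
 |gy-y-\beta\log\chi(g)|\leq\varepsilon|p|^n\qquad\text{for all }g\in G_M,
\]
and $G_M$ surjects onto $\Gamma_n^+$. By Ax's theorem \cite{Ax70}, applied to
$M(\mu_{p^\infty})$, there are $j\geq n+n_0$ and $y'\in M'=M(\mu_{p^j})$ with
$|y-y'|\leq c_3\varepsilon|p|^n$, where $c_3\geq1$ depends only on $p$.

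By \cite{Se72}, the upper ramification breaks of $K_n|K$ are at most
$ne+O(1)$. For large $n$ the same bound holds for $M|K$. So the different of
$M|K$ has $p$-adic valuation at most $n+O(1)$, with a constant independent of
$K'$. The different of $M'|K$ has valuation at least $j-O(1)$, and
$[M':M]=p^{j-n-n_0}$. It follows that the normalized trace
$[M':M]^{-1}\mathrm{Tr}_{M'|M}$ has norm at most a constant $c_4$ independent
of $K'$, $n$ and $j$.

This trace kills $gy'-y'$ and fixes $\beta$. Taking $g\in G_M$ with
$\log\chi(g)=p^{n+n_0}$, we get $|\beta|\,|p|^{n_0}\leq c_3c_4\varepsilon$.
Now let $\varepsilon\to0$.
\end{proof}

\subsection{The bundle $\cE$}
\begin{proposition}\label{p:bundle}
The map $\iota$ induces an isomorphism $\cE\cong\O(1/h)$. It identifies
$\End_{G_K}(\cE)$ with the centralizer of $\rho(W_K)$ in $D$. In particular,
$\cE$ has complex multiplication if and only if $\rho(W_K)$ is commutative.
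\end{proposition}

\begin{proof}
Let $\mathcal V$ be the image of $\iota\colon\g\otimes\O\to\O(1/h)$. It is
generated by global sections, so its slopes are $\geq0$. If it had rank $<h$,
then its degree would be $\leq0$ by stability. It would thus be trivial, with
$\dim H^0(\mathcal V)<h$, contradicting the injectivity of $\iota$ on $\g$. So
the map of bundles is injective, and its cokernel has length one.

Take $\lambda$ as in Lemma~\ref{l:lambda}. Since $\gamma\lambda$ has the
expansion $\delta\lambda$, the function
$\gamma\lambda-_\cG\lambda-_\cG s_\gamma$ has order $\geq p^mc_1$. For large
$n$, its values on $\Gamma_n$ therefore lie in
$p^n\cdot\{x\in\cG(\m):v(x)\geq(p^m-1)c_1\}$. As $m$ is arbitrary, the
elements $z=\ell_j(\lambda)$ show that $\phi=\ell_j\circ\iota$ satisfies the
hypothesis of Lemma~\ref{l:sen}. So the fibre at $\infty$ of our map of
bundles kills $\Theta\neq0$. Since the cokernel has length one, this
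identifies $\O(1/h)$ with $\cE$.

The semilinear automorphism $a_g^{-1}\circ g$ of $\O(1/h)$ extends the action
of $g$ on $\g\otimes\O$, by Theorem~\ref{t:taylor}(3). It is therefore the
action of $g$ on $\cE$. Hence $x\in D$ is equivariant if and only if
\begin{equation}\label{e:equiv}
 g(x)a_g=a_gx\qquad\text{for all }g\in G_K.
\end{equation}
As $W_K$ is dense in $G_K$, this means that $x$ commutes with $\rho(W_K)$. For
the last assertion, recall that every commutative subset of $D$ lies in a
maximal subfield, and that such a subfield has degree $h$ and is its own
centralizer.
\end{proof}

\section{Lifts of the field of norms via deformations of $\cG$}\label{s:lifts}

We fix $E$ with residue field $k$. For a reduced $k$-algebra $R$, put
\[
 \W(R)=W(R^\pf)\otimes_{W(k)}\O_E.
\]
This is the unique flat, $\pi$-adically complete lift of $R^\pf$. It is
functorial in $R$, and we denote a homomorphism and its lift by the same
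letter. In particular, $\varphi$ denotes both $x\mapsto x^q$ and its lift. We
write $\breve\O=\W(\kb)$.

\subsection{Cohen subrings}
We consider the following rings $R$: the fields $X$ and $F$, and rings of power
series in finitely many variables over a perfect $k$-algebra. Each has a
finite $p$-basis.

\begin{definition}
A \emph{Cohen subring} of $\W(R)$ is a $\pi$-adically complete
$\O_E$-subalgebra $B$ such that $B/\pi B$ maps isomorphically onto
$R\subseteq R^\pf$.
\end{definition}

\begin{lemma}\label{l:cohen}
Let $Y_1,\dots,Y_r\in\W(R)$ lift a $p$-basis of $R$.
\begin{enumerate}
\item There is a unique Cohen subring $B$ containing the $Y_i$.
\item Let $f\colon R\to R'$ be a map of $k$-algebras and $B'\subseteq\W(R')$ a
Cohen subring containing the $f(Y_i)$. Then $f(B)\subseteq B'$. If moreover
the preimage of $R'$ in $R^\pf$ is $R$, then $B=f^{-1}(B')$.
\end{enumerate}
\end{lemma}

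\begin{proof}
A ring with a $p$-basis has a flat complete lift. Homomorphisms out of this
lift with given reduction correspond bijectively to lifts of the images of the
$p$-basis \cite[\S1]{BM90}. This gives existence. Modulo $\pi^j$, and for
large $n$, the $p^n$-th power of any lift of $x\in R$ is the Teichm\"uller
element $[x^{p^n}]$. So $B/\pi^j$ is generated over $\O_E$ by the $Y_i$ and
these elements. This proves uniqueness and $f(B)\subseteq B'$. The last
assertion follows by successive approximation modulo powers of $\pi$.
\end{proof}

\begin{remark}
The same fact from \cite{BM90} shows that every lift $A$ of $X$ is isomorphic
to the $\pi$-adic completion of $\O_E[[T]][1/T]$, with $\varphi$ and $\Gamma$
acting by substitutions in $T$. So our definition of a lift agrees with that
of \cite{Be14}.
\end{remark}

If $A$ is a lift of $X$, then the completion of $\varinjlim_\varphi A$ is
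$\W(X)$, compatibly with $\varphi$ and $\Gamma$. Isomorphism classes of lifts
thus correspond to \emph{stable} Cohen subrings of $\W(X)$. Here and below,
stable means mapped into itself by $G_K$ and by $\varphi$.

Deformations of $\cG$ can be described in the same language. A Cohen subring
$B\subseteq\W(\kb[[s]])$ has the form $\breve\O[[S]]$, where $S$ lifts $s$ and
maps to $0$ under $s\mapsto0$. Let $S'$ be its copy in the variable $s'$, and
let $B_2=\breve\O[[S,S']]$ be the Cohen subring of $\W(\kb[[s,s']])$
containing $S$ and $S'$. We call $B$ \emph{Hopf} if $\Delta S\in B_2$. In this
case $\Delta S$ is a formal group law over $\breve\O$ which lifts $\cG$.

\begin{lemma}\label{l:hopf}
This gives a bijection between Hopf Cohen subrings and isomorphism classes of
deformations of $\cG_{\kb}$ to $\breve\O$. An element $x\in\O_D$ lifts to the
deformation if and only if the $\kb$-linear map $x^*\colon s\mapsto x(s)$ sends
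$B$ into itself.
\end{lemma}

\begin{proof}
Let $B'$ be the ring of functions on a deformation. The $\pi$-adic completion
of $\varinjlim_{[p]^*}B'$ is a flat lift of $\kb[[s]]^\pf$, so it is
$\W(\kb[[s]])$. This makes $B'$ a Cohen subring, and the embedding is the only
one which lifts the inclusion modulo $\pi$ and commutes with $[p]^*$. The same
construction applies to the square of the deformation. It is functorial for
homomorphisms of formal groups, in particular for the group law and for
endomorphisms. Conversely, the inclusion of a Hopf Cohen subring commutes with
$[p]^*$, and any $x^*$ that preserves the subring commutes with $\Delta$.
\end{proof}

\subsection{From lifts of $X$ to deformations of $\cG$, and back}
Set $P=F^\pf$ and $P'=P[[s']]^\pf$. The map $\delta$ extends to perfections.
So $\Delta$ and $\delta'$ extend to maps $P[[s]]\to P'[[s]]$, and $G_K$ acts
on $P[[s]]$ preserving $\kb[[s]]$. For a Cohen subring $B=\breve\O[[S]]$, let
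\[
 B_P\subseteq\W(P[[s]])\qquad\text{and}\qquad B_{P'}\subseteq\W(P'[[s]])
\]
be the Cohen subrings containing $S$. Lemma~\ref{l:cohen} gives
$\delta'(B_P)\subseteq B_{P'}$. As $P'$ is perfect, it also gives
$\W(P')\subseteq B_{P'}$, and hence $B_2\subseteq B_{P'}$.

We say that a Cohen subring $A\subseteq\W(X)$ \emph{matches} $B$ if
$\delta(A)\subseteq B_P$. The element $\delta t=t+\theta(s)$ is a $p$-basis of
$P[[s]]$, and $t$ is a $p$-basis of $X$ and of $F$. By Lemma~\ref{l:cohen},
matching subrings therefore determine each other: $B_P$ is the unique Cohen
subring containing $\delta(A)$, and
\begin{equation}\label{e:match}
 A=\W(X)\cap\delta^{-1}(B_P),\qquad B=\W(\kb[[s]])\cap B_P.
\end{equation}

\begin{theorem}\label{t:match}
Matching is a bijection between stable Cohen subrings of $\W(X)$ and stable
Hopf Cohen subrings of $\W(\kb[[s]])$.
\end{theorem}

\begin{proof}
We construct the two directions in turn.

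\subsubsection*{Step 1: A stable $A$ matches a stable $B$}
Let $T\in A$ lift $t$, and let $\mathcal B\subseteq\W(P[[s]])$ be the Cohen
subring containing $\delta T$. It contains $\delta(A)$, so it is stable by
Lemma~\ref{l:cohen}. We show that $\mathcal B$ contains a lift
$S\in\W(\kb[[s]])$ of $s$. Then $\mathcal B=B_P$ for the Cohen subring $B$
containing $S$, and $B$ is stable by \eqref{e:match}.

Suppose that $S$ lies in $\mathcal B$ modulo $\pi^j$. For $j=1$ we may take
$S=[s]$. The image of $S$ in
\[
 M=\W(P[[s]])\big/\big(\mathcal B+\pi^{j+1}\W(P[[s]])\big)
\]
lies in $\pi^jM\cong P[[s]]^\pf/P[[s]]$. Represent it by a series
$c=\sum_{\alpha\notin\Z}c_\alpha s^\alpha$ in $P[[s]]^\pf$.

Let $N$ be a large power of $p$. Then $[s]^N$ lies in $\mathcal B$ modulo
$\pi^{j+1}$, so it acts on $M$. It acts injectively on each
$\pi^iM/\pi^{i+1}M$, whence $[s]^NM\cap\pi^jM=[s]^N\pi^jM$. If $g$ in the
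inertia group is close to $1$, then $a_g(s)$ is $s$-adically close to $s$, so
$gS\equiv S$ modulo $([s]^N,\pi^{j+1})$. It follows that $gc\equiv c$ modulo
$P[[s]]+s^NP[[s]]^\pf$. For $g$ still closer to $1$, this gives
$g(c_\alpha)=c_\alpha$ for all $\alpha<N$.

So each $c_\alpha$ is fixed by an open subgroup of inertia. Some $p$-power $f$
of $c_\alpha$ lies in a finite extension $X'\subseteq F$ of $X$, and
$\gamma f=f$ for $\gamma$ near $1$. By Lemma~\ref{l:exp} we have $\tau f=f$, so
$f\in\bigcap_nX'^{p^n}\subseteq\kb$. Thus $c\in\kb[[s]]^\pf$. We replace $S$
by $S-\pi^j[c]$, continue by induction, and pass to the limit.

\subsubsection*{Step 2: This $B$ is Hopf}
We have $\Delta(\delta T)=\delta'(\delta T)\in B_{P'}$. Lemma~\ref{l:cohen}
gives $\Delta(B_P)\subseteq B_{P'}$, so $\Delta S\in B_{P'}$. Suppose that
$\Delta S\equiv b+\pi^j[c]$ modulo $\pi^{j+1}$, with $b\in B_2$ and
$c\in\kb[[s,s']]^\pf$. As $B_2\subseteq B_{P'}$, we get $c\in P'[[s]]$. So $c$
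involves only integral powers of $s$. Both $\Delta S$ and $B_2$ are symmetric
in the two variables, so the same holds for $s'$. Hence $c\in\kb[[s,s']]$, and
$\Delta S\in B_2$ by induction on $j$.

\subsubsection*{Step 3: A stable Hopf $B$ matches a stable $A$}
We first find $T\in\W(F)$ lifting $t$ with $\delta T\in B_P$. Suppose that
$\delta T\equiv b+\pi^j[c]$ modulo $\pi^{j+1}$, with $j\geq1$, $b\in B_P$ and
$c\in P[[s]]^\pf$. For $j=1$ we may take $T=[t]$. Both $\Delta$ and $\delta'$
send $B_P$ into $B_{P'}$, and they agree on $\delta T$. Therefore
$\Delta c-\delta'c\in P'[[s]]$. For some $m$ we can write
\[
 c=\sum_{i=0}^{p^m-1}b_i\cdot(\delta t)^{i/p^m}\qquad\text{with }b_i\in P[[s]].
\]
The element $\Delta\delta t=\delta'\delta t$ is a $p$-basis of $P'[[s]]$,
since its coefficient of $s$ is a unit. So $\Delta b_i=\delta'b_i$ for $i>0$.
Setting $s=0$ gives $b_i=\delta(b_i(0))$. Hence $c-b_0=\delta(y)$, where
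$y=\sum_{i>0}b_i(0)t^{i/p^m}\in P$. We replace $T$ by $T-\pi^j[y]$ and pass to
the limit as before.

Let $\mathcal A\subseteq\W(F)$ be the Cohen subring containing $T$. By
Lemma~\ref{l:cohen} it equals $\delta^{-1}(B_P)$, so it is stable. The group
$H=\Gal(F|X)$ acts discretely on each $\mathcal A/\pi^j$, and $H^1(H,F)=0$.
Hence $A=\mathcal A^H$ is a Cohen subring of $\W(X)$. It is stable and matches
$B$.
\end{proof}

We can now answer Question~\ref{q}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Proposition~\ref{p:bundle}, we have to show that $X$ lifts if and only if
$\rho(W_K)$ is commutative. For $w\in W_K$ of degree $m\geq0$ we have
$\rho(w)\in\O_D$, and
\begin{equation}\label{e:frob}
 \varphi^m=\rho(w)^*\circ w\qquad\text{on }\kb[[s]].
\end{equation}
Indeed, the two sides agree on $\kb$, and both send $s$ to
$a_w(\rho(w)(s))=s^{q^m}$.

Suppose that $X$ lifts, and let $B$ be given by Theorem~\ref{t:match}. By
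\eqref{e:frob}, each $\rho(w)^*$ with $\deg w\geq0$ sends $B$ into itself. So
these $\rho(w)$ lift to endomorphisms of a one-dimensional formal group over
$\breve\O$. In characteristic zero such endomorphisms are determined by their
linear terms, so they commute. Thus $\rho(W_K)$ is commutative.

Conversely, suppose that $\rho(W_K)$ lies in a maximal subfield $L\subseteq D$.
The action on the tangent space of $\cG$ embeds the residue field $k_L$ into
$\kb$. Comparing linear terms in \eqref{e:equiv} shows that $k_L\subseteq k$.
Define $E$ by $\O_E=\O_L\otimes_{W(k_L)}W(k)$.

Now $\cG_{\kb}$ is a formal $\O_L$-module of height one. It has a unique
deformation to a formal $\O_L$-module over $\breve\O$, its canonical lift
\cite{Gr86}. Let $B$ be the associated Hopf Cohen subring. An element
$g\in G_K$ acts $\O_E$-linearly on $\W(\kb[[s]])$. It commutes with $\Delta$,
and with $x^*$ for $x\in\O_L$ by \eqref{e:equiv}. So $g(B)$ is again a
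deformation of this formal $\O_L$-module, and $g(B)=B$ by uniqueness and
Lemma~\ref{l:hopf}. By \eqref{e:frob} with $m=1$, we also have
$\varphi(B)\subseteq B$. Thus $B$ is stable, and Theorem~\ref{t:match} yields a
lift of $X$.
\end{proof}

\section{Extensions with and without complex multiplication}\label{s:examples}

It remains to compute. By construction, $\End_{G_K}(\cE)$ consists of the
equivariant endomorphisms of $\g\otimes B_e$ which preserve the
$B_\dR^+$-lattice of $\cE$. We will use that $B_e^{G_K}=\Q_p$.

\subsection{Abelian extensions}
\begin{proof}[Proof of Theorem~\ref{t:examples}(1)]
Here $G_K$ acts trivially on $\g$. So $\Theta\in\g\otimes K$, and
$\End_{G_K}(\cE)$ is the algebra of endomorphisms of $\g$ that preserve the
line $C\Theta$. Evaluation at $\Theta$ is an isomorphism $\g^\vee\to\Omega$.
Under transposition, our algebra becomes the field
$\{y\in K:y\Omega\subseteq\Omega\}$. This field has degree $h=\dim\Omega$ if
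and only if $\Omega$ is one-dimensional over it.
\end{proof}

\subsection{An obstruction in the non-abelian case}
\begin{proof}[Proof of Theorem~\ref{t:examples}(2)]
Let $L\subseteq\End_{G_K}(\cE)$ be a field of degree $h$. Since $\Theta$ is
invariant, there is an equivariant exact sequence
\[
 0\to\g\to H^0(\cE)\to C(-1).
\]
Suppose that $-1$ is not an eigenvalue of $\ad\Theta$ on
$\mathfrak a\otimes C$, for an ideal $\mathfrak a\neq0$. This ideal is stable
under an open subgroup $G_{K'}$, and its Sen operator is $\ad\Theta$. So there
is no non-zero $G_{K'}$-equivariant linear map $\mathfrak a\to C(-1)$. It
follows that $x\mathfrak a\subseteq\g$ for all $x\in L$. By dimension,
$\g=L\mathfrak a$ is then a one-dimensional $L$-vector space. The adjoint
action commutes with $L$, so $\ad\xi\in L$ for every $\xi\in\g$. As $\ad\xi$
kills $\xi$, it is zero. Thus $\g$ is abelian, contrary to our assumption.
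\end{proof}

\subsection{A lift with simple Lie algebra}
\begin{proof}[Proof of Theorem~\ref{t:examples}(3)]
Let $L=\Q_p(z)$ be a cubic extension, and let
$\mathfrak d=\mathfrak{sl}_2(\Q_p)$. Let $\mathfrak b\subseteq\mathfrak d_L$ be
the stabilizer of $[z:1]\in\mathbb P^1(L)$, and let
$\mathfrak n=\mathfrak b^\perp$ be its nilradical. A non-zero element of
$\mathfrak d\cap\mathfrak b$ would give an equation of degree at most two for
$z$. Hence
\begin{equation}\label{e:cubic}
 \mathfrak d\cap\mathfrak b=0.
\end{equation}

Consider the filtered $\varphi$-module over $L$ obtained from $\mathfrak d$
with trivial Frobenius and with
\[
 \mathrm{Fil}^{-1}=\mathfrak d_L,\qquad\mathrm{Fil}^0=\mathfrak b,\qquad
 \mathrm{Fil}^1=\mathfrak n,\qquad\mathrm{Fil}^2=0.
\]
Its Hodge and Newton numbers are $0$. Its sub-$\varphi$-modules come from
subspaces of $\mathfrak d$ and have Newton number $0$. By \eqref{e:cubic}, a
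line has Hodge number $-1$. A plane does not span $\mathfrak b$, and its span
does not contain $\mathfrak n$, by \eqref{e:cubic} applied to its orthogonal
complement. So it also has Hodge number $-1$. Our module is therefore weakly
admissible and simple. By \cite{CF00}, it comes from an irreducible
crystalline representation $V$ of $G_L$.

The Lie bracket respects the filtration. So $V$ is a form of
$\mathfrak{sl}_2$, and $G_L$ acts through $\mathrm{Aut}(V)$, whose Lie algebra
is $V$. The Lie algebra of the image of inertia is a subrepresentation of $V$.
It is non-zero because $V$ has non-zero Hodge--Tate weights, so it is all of
$V$. Let $K_\infty|L$ be the extension cut out by $V$, and let $K$ be its
maximal unramified subextension. Then $K|L$ is finite, $K_\infty|K$ is totally
ramified, and $\g=V$.

Choose a basis $e_1,e_0,e_{-1}$ of $\mathfrak d_L$ with
$e_i\in\mathrm{Fil}^i$. Then $V\otimes B_e=\mathfrak d\otimes B_e$, and the
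elements $t_\dR^{-i}e_i$ form a basis of $V\otimes B_\dR^+$. The group $G_K$
acts on them through $\chi^{-i}$. So the invariant element
$\Theta\in V\otimes C$ is a multiple of $e_0$, and the lattice of $\cE$ is
\[
 \langle t_\dR^{-1}e_1,\ t_\dR^{-1}e_0,\ t_\dR e_{-1}\rangle
 =\mathfrak b\otimes_Lt_\dR^{-1}B_\dR^++\mathfrak d\otimes t_\dR B_\dR^+.
\]
Every endomorphism of $\mathfrak d$ whose $L$-linear extension preserves
$\mathfrak b$ thus defines an element of $\End_{G_K}(\cE)$.

By \eqref{e:cubic}, the map $\mathfrak d\to\mathfrak d_L/\mathfrak b\cong L$
is an isomorphism of $\Q_p$-vector spaces. It identifies $\mathfrak b$ with the
kernel of the multiplication $L\otimes_{\Q_p}L\to L$. The action of $L$ on the
first factor preserves this kernel. So $L\subseteq\End_{G_K}(\cE)$, and $X$
lifts by Theorem~\ref{t:main}.
\end{proof}

\end{document}
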